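\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Disk}{\mathbb D}
\newcommand{\Mandel}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\WW}{\mathcal W}
\newcommand{\Ann}{\mathcal A}
\newcommand{\ee}{\mathbf e}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rot}{\operatorname{rot}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Scaling of limbs at Siegel parameters]{Scaling of the limbs of the Mandelbrot set\\ at Siegel parameters of bounded type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the size of the limbs of the Mandelbrot set $\Mandel$ near a Siegel parameter $c(\theta)$ of bounded type on the main cardioid. We prove that: a) every point of the $p/q$-limb is at distance comparable to $|p/q-\theta|$ from $c(\theta)$, so that for periodic $\theta$ whole limbs scale at the universal rate, up to a bounded factor; b) the $p/q$-limb has diameter comparable to $q^{-2}$ if the partial quotients of $p/q$ are bounded, which confirms Milnor's conjecture for bounded type; c) the parameter ray lands at $c(\theta)$ non-tangentially, and $\Mandel$ is locally connected at $c(\theta)$ with a linear modulus. The main tool is a version of the Yoccoz inequality that works at deep renormalization scales.
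\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main themes}
Let $\HH$ be the main hyperbolic component of $\Mandel$, and let $c(\theta)\in\partial\HH$ be the parameter with rotation number $\theta$. A limb $\LL_{p/q}$ is attached at every $c(p/q)$. The inequality of Pommerenke, Levin and Yoccoz \cite{Po,Le,H} gives $\diam\LL_{p/q}=O(1/q)$, and Milnor \cite{Mi1} conjectured that the true bound is $O(1/q^2)$.

This question underlies the observed self-similarity of $\Mandel$ at Siegel parameters. For $\theta$ of periodic type, Dudko, Lyubich and Selinger \cite{DLS} proved a scaling law at $c(\theta)$ for the centers of satellite components. Dudko and Lyubich \cite[Theorem 1.1]{DL1} extended it to certain sequences of ternary satellite copies of $\Mandel$. Inside these copies they found parameters at which $\Mandel$ is locally connected and whose Julia sets are locally connected and have positive area. The local connectivity statements have since been proved for all bounded combinatorics \cite{DL2}. The scaling statement has remained confined to special parameters. In particular, \cite{DL1} leaves open whether a whole limb, or even a primary copy, stays bounded after rescaling, and ties this to the existence of parameter rays in a limiting transcendental family \cite[\S6.5]{DL1}.

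On the near-parabolic side, Kapiamba \cite{K1,K2} proved Milnor's bound for rationals whose continued fractions have bounded \emph{length}. In unpublished work reported in \cite{DLS}, Levin and Shishikura bounded the distance between the root and the center of the $p/q$-satellite component by $O(1/q^2)$. The recent theory of neutral renormalization \cite{DL3,DLL} covers all rotation numbers, but its maps lie on the cardioid itself.

Here we treat continued fractions of arbitrary length with bounded \emph{entries}. We extend the scaling law of \cite{DL1}, as a two-sided estimate, from special copies to the entire Mandelbrot set and from periodic type to bounded type.

\subsection{Statement of the results}
Let $\Theta_N$ be the set of numbers in $(0,1)$, rational or not, that have a continued fraction expansion with all entries at most $N$. Every $c\in\Mandel\setminus\HH$ has a rotation number $\rot(c)$: it is $p/q$ on $\LL_{p/q}$ and $\theta$ at $c(\theta)$. We write $\|\cdot\|$ for the distance to the nearest integer. The constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $N$.

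\begin{thm}[Scaling]\label{thm:main}
For every irrational $\theta\in\Theta_N$ and every $c\in\Mandel\setminus\HH$,
\[|c-c(\theta)|\asymp\|\rot(c)-\theta\|.\]
\end{thm}

No assumption is made on $\rot(c)$ or on the position of $c$ in its limb.

The molecule map of \cite{DLS,DL1} acts on rotation numbers by $R(\rho)=\rho/(1-\rho)$ for $\rho\le1/2$ and $R(\rho)=(2\rho-1)/\rho$ for $\rho\ge1/2$. Let $\theta$ be an irrational periodic point of $R$ with multiplier $\lambda_\star>1$, and let $g\colon[0,1]\to[0,1]$ be the inverse branch of the return map that fixes $\theta$.

\begin{cor}\label{cor:molecule}
Suppose $c_0,c_{-1},c_{-2},\ldots\in\Mandel\setminus\HH$ satisfy $\rot(c_{-n})=g^n(\rot(c_0))$. Then
\[|c_{-n}-c(\theta)|\asymp\lambda_\star^{-n}\,|c_0-c(\theta)|,\]
with constants depending only on $\theta$.
\end{cor}

This applies to the backward orbit of any parameter, any small copy, or any limb under the molecule map.

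\begin{thm}[Size of limbs]\label{thm:limbs}
If $p/q\in\Theta_N$, then $\diam\LL_{p/q}\asymp q^{-2}$.
\end{thm}

The \emph{escaping time} of a parameter $c$ is $m(c)=-\log_2G_c(c)$, where $G_c$ is the Green function of $z^2+c$.

\begin{thm}\label{thm:ray}
Let $\theta\in\Theta_N$ be irrational.
\begin{itemize}
\item {\bf Escaping time:} $m(c)\gtrsim|c-c(\theta)|^{-1/2}$ for $c$ near $c(\theta)$.
\item {\bf Parameter ray:} for large $m$, the point of escaping time $m$ on the ray landing at $c(\theta)$ is at distance $\asymp m^{-2}$ both from $c(\theta)$ and from $\partial\HH$.
\item {\bf Linear local connectivity:} every $c\in\Mandel$ is joined to $c(\theta)$ by a connected subset of $\Mandel$ of diameter $O(|c-c(\theta)|)$.
\end{itemize}
\end{thm}

Two stronger statements are not proved here. Our constants depend on $N$, so Milnor's conjecture remains open in general. Also, we show that rescaled limbs stay bounded and nondegenerate, but not that they converge. Thus, on the ternary copies it covers, the $C^{1+\varepsilon}$-conformality of \cite{DL1} is more precise than Corollary~\ref{cor:molecule}. We add nothing to the area statement of \cite{DL1}.

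\subsection{Outline of the paper}
{\bf Section~\ref{s:back}} collects background. In {\bf Section~\ref{s:Siegel}} we locate the external rays that land on the Siegel disk. In {\bf Section~\ref{s:motion}} we show that the geometry seen by $k$ iterates persists on a parameter disk on which the critical point does not escape too soon.

{\bf Section~\ref{s:Yoccoz}} contains the main estimate. The Yoccoz inequality is a length--area argument on the quotient torus of the $\alpha$-fixed point. There a ray of period $q$ becomes a closed curve, covered by $q$ tubes lying in the basin of infinity. We want to use only about $q/k$ thick tubes, each following the ray for $k$ iterates. Thick tubes meet the Julia set, so the critical orbit may enter them and their lifts may branch. We show that rays cannot wander far from the Siegel disk, and that a visit of the critical orbit at time $n$ spoils only a fraction $O(1/n)$ of the lifts. Tubes of two sizes then suffice, and their total number is $o((q/k)^2)$.

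In {\bf Section~\ref{s:proofs}} the main estimate is used twice. It first shows that the parameter disk of Section~\ref{s:motion} has radius $\gtrsim k^{-2}$. It then shows that the parameter ray enters this disk in time $O(k)$.

\subsection{Remarks about the method}
We use no renormalization operator. The torus argument comes from \cite{Po,Le,H}. Pulling back thick neighborhoods of ray segments is the idea of Douady's landing theorem, see \cite[\S18]{Mi3}. The distortion and expansion arguments in Section~\ref{s:Siegel} are of the kind used by McMullen \cite{McM}. Enclosing limbs by parameter rays is the strategy of \cite{K1,K2} and of \cite[\S6.5]{DL1}. To our knowledge, the new ingredients are the count of branched lifts and the bootstrap in Proposition~\ref{prop:disk}.

\section{Background on rays and limbs}\label{s:back}

\subsection{Coordinates}
Put $\ee(x)=e^{2\pi ix}$ and $f_u(z)=\ee(u)z+z^2$. This map is affinely conjugate to $z^2+c(u)$, where $c(u)=\ee(u)/2-\ee(u)^2/4$. On a disk of definite radius around any $\theta\in\Theta_N$, the map $u\mapsto c(u)$ is bi-Lipschitz, the half $\Im u>0$ corresponds to $\HH$, and $0$ is the $\alpha$-fixed point. We use $u$ as the parameter there.

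Let $G_u$ be the Green function and $v_u$ the critical value of $f_u$. The \emph{escaping time} is $T_u=-\log_2G_u\in(-\infty,\infty]$. Thus $T_u\circ f_u=T_u-1$, and we write $m(u)=T_u(v_u)$. The B\"ottcher coordinate is defined on $\{T_u<m(u)+1\}$. We denote by $R^u_t(\tau)$ the point with external angle $t$ and time $\tau$. A \emph{B\"ottcher box} is a set defined by an interval of angles and an interval of times.

Since $\Mandel$ is a continuum, on bounded sets
\begin{equation}\label{eq:metric}
\text{the hyperbolic density of $\C\setminus\Mandel$ at $c$ is }\gtrsim1/\dist(c,\Mandel).
\end{equation}

\subsection{Rotation sets}
(See \cite{BS}.) For $\rho\in(0,1)$ and $x\in\R/\Z$, set
\[t_\rho(x)=\sum_{j\ge1}\big(\lfloor x+j\rho\rfloor-\lfloor x+(j-1)\rho\rfloor\big)2^{-j}.\]
Then $2t_\rho(x)=t_\rho(x+\rho)$ modulo $1$, and $t_\rho$ is monotone on $[0,1)$. The first $n$ binary digits of $t_\rho$ are constant between consecutive points of $\{-i\rho:0\le i\le n\}$, and $t_\rho$ jumps by at least $2^{-i-1}$ at $-i\rho$. We use three elementary facts.

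\smallskip
\noindent(R1) Let $\rho\in\Theta_N$ have denominator $q\le\infty$, and let $n\le q$. Any $n$ consecutive multiples of $\rho$ cut the circle into arcs of length $\asymp1/n$. Hence $\|t_\rho(x)-t_\rho(x')\|\le2^{-n}$ implies $\|x-x'\|\lesssim1/n$.

\smallskip
\noindent(R2) Let $\theta\in\Theta_N$ be irrational and let $n^2|\rho-\theta|$ be small. As $\rho$ moves to $\theta$, the points $-i\rho$ with $i\le n$ move by $O(1/n)$ and do not collide. So for every $x$ there is $x'$ with $\|x-x'\|\lesssim1/n$ such that $t_\rho(x)$ and $t_\theta(x')$ share their first $n$ digits.

\smallskip
\noindent(R3) For irrational $\theta$ put $t_\theta=t_\theta(\theta)$. Its $j$th digit is $\lfloor(j+1)\theta\rfloor-\lfloor j\theta\rfloor$. So its first $n$ digits are constant between consecutive fractions with denominators at most $n+1$. The one-sided limits $t^\pm_{p/q}$ of $t_\theta$ at $p/q$ satisfy $t^+_{p/q}=t_{p/q}(p/q)$ and $t^+_{p/q}-t^-_{p/q}=1/(2^q-1)$.

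\subsection{Wakes}
(See \cite{H,Mi2}.) The parameter rays of angles $t^\pm_{p/q}$ land at $c(p/q)$ and bound the open wake $\WW_{p/q}$. The limb is $\LL_{p/q}=\Mandel\cap\overline{\WW}_{p/q}$. For every parameter in the wake, whether in $\Mandel$ or not, the $q$ rays with angles $t_{p/q}(x)$ land at the repelling $\alpha$-fixed point with combinatorial rotation number $p/q$. The set $\Mandel$ is the union of $\overline\HH$ and the limbs. For irrational $\theta$, the parameter ray of angle $t_\theta$ lands at $c(\theta)$. We call it the \emph{$\theta$-ray}.

\subsection{Bounded degree}\label{ss:degree}
We use the following standard fact, see \cite{CJY}. Let $F\colon U'\to U$ be a proper holomorphic map of degree at most $D$ between hyperbolic disks, and let $E\subset U$ have hyperbolic diameter at most $A$. Then every component of $F^{-1}(E)$ has hyperbolic diameter in $U'$ bounded in terms of $A$ and $D$.

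\section{External structure of the Siegel map}\label{s:Siegel}

Fix an irrational $\theta\in\Theta_N$. In this section $f=f_\theta$ and $T=T_\theta$. Let $Z$ be the Siegel disk of $f$. We rely on two theorems.
\begin{itemize}
\item (Douady--Ghys, Herman--\'Swi\k{a}tek; see \cite{PZ,McM}.) There are $K=K(N)$ and a $K$-quasiconformal map $\Psi\colon\C\to\C$, conformal on $\Disk$, that conjugates the rotation of $\overline\Disk$ by $\theta$ to $f|\overline Z$. The point $\Psi(1)$ is critical.
\item (Petersen \cite{Pe}.) The Julia set of $f$ is locally connected. The ray of angle $t_\theta(x)$ lands at $\Psi(\ee(x))$.
\end{itemize}
We use $w=\Psi^{-1}$ as a coordinate. The \emph{height} of $z$ is $h(z)=|w(z)|-1$. The argument $\arg z\in\R/\Z$ and the word ``radial'' refer to $w(z)$. Put
\[B(x,s)=\{z:|w(z)-\ee(x)|<s\},\qquad d(x,s)=\diam B(x,s).\]
Since $\Psi$ is uniformly quasisymmetric, a ratio of distances from a point is small, or bounded, in the coordinate $z$ if and only if it is so in the coordinate $w$. We use this without comment.

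\begin{lem}\label{lem:Holder}
If $s'\le s\le1$, then $d(x,s')\gtrsim(s'/s)^{2-1/K}d(x,s)$.
\end{lem}
\begin{proof}
We use Lehto's majorant argument. Multiplying the Beltrami coefficient of $\Psi$ by a complex parameter, we get a holomorphic family $\Psi_a$, $a\in\Disk$, of maps conformal on $\Disk$, with $\Psi_0$ linear and $\Psi_{(K-1)/(K+1)}=\Psi$. By the Koebe Theorem, the harmonic function
\[a\mapsto\log\left|\frac{\Psi_a'((1-s')\ee(x))}{\Psi_a'((1-s)\ee(x))}\right|+\log\frac{8s}{s'}\]
is nonnegative. By Harnack's inequality, its value at $(K-1)/(K+1)$ is at least $K^{-1}\log(8s/s')$. It remains to note that $d(x,s)\asymp s|\Psi'((1-s)\ee(x))|$.
\end{proof}

\begin{lem}\label{lem:pullback}
There are $\kappa_0>0$ and $C_0\ge2$ with the following property. Let $s\le\kappa_0/j$, and let $W$ be the component of $f^{-j}(B(x+j\theta,s))$ containing $\Psi(\ee(x))$. Then
\[B(x,s/C_0)\subset W\subset B(x,C_0s).\]
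\end{lem}
\begin{proof}
By (R1), if $\kappa_0$ is small then a much larger concentric ball contains at most one of the critical values $\Psi(\ee(i\theta))$, $1\le i\le j$. So it pulls back with degree at most $2$. By \S\ref{ss:degree} and the Schwarz and Koebe lemmas, $W$ has bounded shape: $B(x,r)\subset W\subset B(x,O(r))$ for some $r$. On $\overline Z$ the map $f^j$ is an isometry in the coordinate $w$. Since $W$ contains the rotated arc of $\partial Z$, we have $r\gtrsim s$. Since $B(x,r)\cap\overline Z$ maps into $B(x+j\theta,s)$, we have $r\lesssim s$.
\end{proof}

Consequently,
\begin{equation}\label{eq:forward}
f^j(B(x,s))\subset B(x+j\theta,C_0s)\qquad\text{if }s\le\kappa_0/(C_0j).
\end{equation}
A point of small height $s>0$ therefore stays bounded for $\asymp1/s$ iterates. This gives
\begin{equation}\label{eq:height}
h(z)\gtrsim1/(T(z)+1)\qquad\text{if }0\le T(z)<\infty.
\end{equation}

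\begin{lem}\label{lem:rays}
If $\tau\ge1$ and $\|t-t_\theta(x)\|\le2^{2-\tau}$, then $R^\theta_t(\tau)\in B(x,O(1/\tau))$.
\end{lem}
\begin{proof}
We work in the hyperbolic metric of the annulus $\Ann=\{T>0\}\setminus\overline Z$. The postcritical set lies in $\partial Z$. So $f^j\colon f^{-j}(\Ann)\to\Ann$ is a covering, and $f^{-j}(\Ann)\subset\Ann$.

\emph{Claim.} If $z\in f^{-j}(\Ann)$ and $h(f^jz)\gtrsim1/j$, then $f^j$ expands at $z$ by a definite factor $1+\eta$.

By the Schwarz Lemma, it suffices to find a point of $\Ann\setminus f^{-j}(\Ann)$ at bounded distance from $z$. If $h(z)$ is not small, take a point of $\{T=1\}$. Otherwise let $i=\min(j,\lfloor1/h(z)\rfloor)$. By \eqref{eq:forward}, $i\asymp1/h(z)$. By (R1) there is $n<i$ with $\|\arg z+n\theta\|\lesssim1/i$. The map $f^{n+1}$ sends $\Psi(\ee(-n\theta))$ to the critical value with local degree $2$. So the point $\Psi((1-\kappa_0/(2i))\ee(\theta))\in Z$ has an $f^{n+1}$-preimage $z'\notin\overline Z$ in $B(-n\theta,O(1/i))$, by Lemma~\ref{lem:pullback}. By \eqref{eq:forward}, $h(z')\gtrsim1/i$. Thus $z'$ is the required point, and the Claim follows.

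Write $R_x$ for the ray of angle $t_\theta(x)$. Put $y(x,\tau)=\Psi((1+\kappa_1/\tau)\ee(x))$, where $\kappa_1$ is a small constant. Going down $R_x$ to its landing point and then up the radial segment defines a homotopy class of paths in $\Ann$ from $R_x(\tau)$ to $y(x,\tau)$. Let $D(\tau)$ be the supremum over $x$ of the length of the geodesic in this class. It is finite because the Julia set is locally connected.

Let $j\le\tau\le3j$. Both ends of the geodesic have height $\gtrsim1/\tau$. Since $\Psi$ induces a quasi-isometry of universal covers, stability of quasi-geodesics shows that the whole geodesic has height $\gtrsim1/\tau$. Lift it by $f^j$, starting at $R_{x-j\theta}(\tau+j)$. By the Claim, the lift is shorter by the factor $1+\eta$. It ends at the endpoint $y'$ of a lift of the radial segment issuing from $\Psi(\ee(x-j\theta))$. By Lemma~\ref{lem:pullback} that lift lies in $B(x-j\theta,2C_0\kappa_1/\tau)$, and by \eqref{eq:forward}, $h(y')\gtrsim1/\tau$. So a path of bounded length joins $y'$ to $y(x-j\theta,\tau+j)$ and completes the lift to a path in the right class. Therefore
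\[D(\tau+j)\le D(\tau)/(1+\eta)+O(1).\]
For $\tau\in[1,2]$ we also have $D(\tau)\le D(\tau+1)+O(1)$, so the case $j=1$ gives $D(\tau)\lesssim1$. Every $\tau'\ge2$ equals $\tau+j$ with $j=\lfloor\tau'/2\rfloor$. By induction, $D$ is bounded.

This proves the lemma for $t=t_\theta(x)$. For other $t$, the equipotential arc from $R^\theta_t(\tau)$ to $R_x(\tau)$ has bounded length in $\{0<T<\infty\}$, and hence in $\Ann$.
\end{proof}

\section{Holomorphic motion of rays}\label{s:motion}

We keep the coordinate $w$ of $f_\theta$, and use it in the dynamical planes of nearby maps as well. For $0<\delta\le1$ and an integer $k\ge1$, consider the condition
\begin{equation}\tag{$*_{\delta,k}$}
m(u)>j\quad\text{whenever}\quad|u-\theta|<\delta/j^2,\qquad j=1,\dots,k.
\end{equation}
Under this condition, the points $R^u_t(\tau)$ with $\tau\le j$ move holomorphically, without collisions, over the $j$th disk. It is essential that \emph{no constant in Sections~\ref{s:motion} and~\ref{s:Yoccoz} depends on $\delta$}.

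\begin{lem}\label{lem:motion}
Assume $(*_{\delta,k})$, and let $\varepsilon=k^2|u-\theta|/\delta\le1/2$. If $z=R^\theta_t(\tau)$ with $0\le\tau\le k$, then
\[|R^u_t(\tau)-z|\lesssim\varepsilon\,d(\arg z,h(z)).\]
\end{lem}
\begin{proof}
For bounded $k$ this is the Cauchy estimate, so let $k$ be large. First consider the ray of angle $t_\theta(x)$. Fix a large constant $\Lambda$. Given $\tau\in[\Lambda,k]$, write $\tau=\tau_n$, where $\tau_i=\Lambda^i\tau_0$ and $\tau_0\in[1,\Lambda)$. Let $z_i(u)$ be the point of time $\tau_i$ on the ray, and put $\Delta_i=z_i-z_{i-1}$. By \eqref{eq:height} and Lemma~\ref{lem:rays}, $|\Delta_i(\theta)|\asymp d(x,1/\tau_i)$.

On the disk of radius $\delta/\lceil\tau_i\rceil^2$, the function $\Delta_i/\Delta_{i-1}$ omits $0,-1,\infty$, and at the center it has modulus $\asymp1$. By the Schottky and Cauchy estimates, its logarithm changes between $\theta$ and $u$ by $O(\tau_i^2|u-\theta|/\delta)$. The same bound holds for $\log\Delta_1$ and for $z_0$. Summing a geometric series, we get
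\begin{equation}\label{eq:Delta}
|\Delta_i(u)-\Delta_i(\theta)|\lesssim\tau_i^2\,d(x,1/\tau_i)\,|u-\theta|/\delta.
\end{equation}
By Lemma~\ref{lem:Holder}, $\tau_i^2d(x,1/\tau_i)\lesssim(\tau_i/\tau_n)^{1/K}\tau_n^2d(x,1/\tau_n)$. Summing \eqref{eq:Delta} over $i$ therefore gives $|z_n(u)-z_n(\theta)|\lesssim\varepsilon\,d(x,1/\tau_n)$.

For a general $z$, take $x=\arg z$ and choose $\tau_n\in[\Lambda,k]$ with $\tau_n\asymp1/h(z)$. This is possible by \eqref{eq:height}. The function $(R^u_t(\tau)-z_{n-1}(u))/\Delta_n(u)$ is bounded at $\theta$. On the disk of radius $\delta/k^2$ it is either constant or omits $0,1,\infty$. So it changes by $O(\varepsilon)$, and the lemma follows.
\end{proof}

Fix a small constant $\kappa\le\kappa_0/(2C_0)$ such that $h\ge2\kappa/k$ on $\{T_\theta=k\}$ for all $k\ge1$. Put $Y_k=\{h\le\kappa/k\}$; this is a closed disk containing $\overline Z$.

\begin{lem}\label{lem:close}
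There is $\varepsilon_0>0$ such that $(*_{\delta,k})$ and $|u-\theta|\le\varepsilon_0\delta/k^2$ imply the following, for all $0\le j\le k/2$.
\begin{enumerate}
\item $T_u>k$ on $Y_k$, and $v_u\in Y_k$.
\item If $|h(z)|\le\kappa/k$, then $|w(f_u^jz)-w(f_\theta^jz)|\le\kappa/(4C_0^2k)$.
\item If $z\in Y_k$, then $|w(f_u^jz)-\ee(j\theta)w(z)|\lesssim1/k$.
\end{enumerate}
\end{lem}
Note that the hypotheses for $k$ imply the hypotheses for every smaller integer.
\begin{proof}
(1) By Lemma~\ref{lem:motion}, there is $\varepsilon_1>0$ such that the curve $\{T_u=k\}$ misses $Y_k$ when $|u-\theta|\le\varepsilon_1\delta/k^2$. Since $Y_k$ is connected and contains $0$, we get $T_u>k$ on $Y_k$. By Lemma~\ref{lem:Holder}, $|v_u-v_\theta|\lesssim\varepsilon_0/k^2\lesssim\varepsilon_0\,d(\theta,1/k)$. So $v_u\in Y_k$ if $\varepsilon_0$ is small.

(2) We may assume that $k$ is large. Put $y=\arg z+j\theta$. Let $a(u)$ and $b(u)$ be the points of times $k/2$ and $k/(2\Lambda)$ on the ray of angle $t_\theta(y)$. On the disk of radius $\varepsilon_1\delta/k^2$ we have $T_u(f^j_uz)>k/2$, so $(f_u^jz-a(u))/(b(u)-a(u))$ omits $0,1,\infty$. At $\theta$ this function is bounded, by \eqref{eq:forward}. The Schottky and Cauchy estimates, together with Lemma~\ref{lem:motion}, give $|f_u^jz-f_\theta^jz|\lesssim\varepsilon_0\,d(y,1/k)$. Now take $\varepsilon_0$ small.

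(3) For $|h(z)|\le\kappa/k$ this follows from (2) and \eqref{eq:forward}. By (2), $f_u^j$ maps the curve $\{h=-\kappa/k\}$ into $Z$, so it maps the enclosed disk into $Z$. On that disk $w\circ f_u^j-\ee(j\theta)w$ is holomorphic, and the maximum principle applies.
\end{proof}

\section{The renormalized Yoccoz inequality}\label{s:Yoccoz}

\begin{thm}\label{thm:key}
For all $N$ and $L$ there are positive constants $\varepsilon_0,k_0,M_0,C$ with the following property. Suppose that
\begin{itemize}
\item $\theta\in\Theta_N$ is irrational and satisfies $(*_{\delta,k})$, with $k\ge k_0$;
\item $p/q\in\Theta_N$, $q\ge M_0k$, and $|p/q-\theta|\le\varepsilon_0/k^2$;
\item $|u-\theta|\le\varepsilon_0\delta/k^2$, $c(u)\in\WW_{p/q}\setminus\Mandel$, and $q/L\le m(u)\le q$.
\end{itemize}
Then
\[\left|u-\frac pq\right|^2\le C\,\frac{|\Im u|}{k^2}\left(\frac kq\right)^{1/3}.\]
\end{thm}

The proof occupies this section. We drop $u$ from the notation, so $f=f_u$, $T=T_u$, $v=v_u$ and $m=m(u)$. We write
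\[\rho=p/q,\qquad M=q/k.\]
Implied constants may depend on $L$. We take $\varepsilon_0$ small and $k_0,M_0$ large whenever needed.

\subsection{Tails of rays}
Call a pair $(t,x)$ \emph{$\tau$-admissible} if $\|t-t_\rho(x)\|\le2^{1-\tau}$. Such a pair is admissible for all smaller $\tau$, and $(2t,x+\rho)$ is $(\tau-1)$-admissible. By (R2), \eqref{eq:height}, and Lemmas~\ref{lem:rays} and~\ref{lem:motion}, for $1\le\tau\le k$ we have
\begin{equation}\label{eq:position}
\begin{aligned}
&h(R_t(\tau))\gtrsim1/\tau&&\text{for all }t,\\
&R_t(\tau)\in B(x,O(1/\tau))&&\text{if $(t,x)$ is $\tau$-admissible.}
\end{aligned}
\end{equation}

A \emph{tail based at $x$} is an arc $R_t[k,\tau]$, where $k\le\tau\le m$ and $(t,x)$ is $\tau$-admissible. The external angle $t$ of $v$ lies between $t^-_\rho$ and $t^+_\rho$, and $m\le q$. So $(t,\rho)$ is $m$-admissible. Hence $f^n(v)$ lies on a tail if $m-n\ge k$, and is located by \eqref{eq:position}, with $x=(n+1)\rho$, if $1\le m-n\le k$.

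\begin{lem}\label{lem:tails}
If $M/k$ is small enough, then every tail based at $x$ lies in $B(x,O(M/k))$.
\end{lem}
\begin{proof}
Choose $A$ so that every tail starts in $B(x,A/k)$, and put $Y=\{h\le A/k\}$. Apply Lemma~\ref{lem:close}(3) with $\lfloor\kappa k/A\rfloor$ in place of $k$. We get an integer $j_0\asymp k$, $j_0\le k/2$, such that
\begin{equation}\label{eq:drift}
|w(f^{j_0}z)-\ee(j_0\rho)w(z)|\lesssim1/k\qquad\text{for }z\in Y.
\end{equation}
In particular $f^{j_0}(Y)\subset Y^+=\{h\le A^+/k\}$ for some constant $A^+\ge A$.

\emph{Step 1: barriers.} Let $A_1$ be a large constant. Given $y\in\R/\Z$, $A_1/k\le r\le1/100$ and $1\le\sigma\le k/A_1$, let $\Gamma(y,r,\sigma)$ be the closed curve formed by:
\begin{itemize}
\item the two ray segments with angles $t_\rho(y\pm r)$ and times in $[\sigma,k]$;
\item the equipotential arc of time $\sigma$ from angle $t_\rho(y-r)$ to angle $t_\rho(y+r)$;
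\item the \emph{bottom path}, which goes radially from the two points of time $k$ to the circle $\{h=-r\}$ and joins them along the short arc of this circle.
\end{itemize}
By \eqref{eq:position}, the equipotential arc misses $Y^+$, and the ray segments meet $Y^+$ only in $B(y\pm r,O(1/k))$. So, for large $A_1$,
\[\Gamma\cap Y^+\subset B(y,10r)\setminus B(y,r/2).\]
The radial segment from a point of $B(y,r/2)\cap Y^+$ to $0$ crosses $\Gamma$ exactly once. Thus $\Gamma$ separates $B(y,r/2)\cap Y^+$ from the connected set $Y^+\setminus B(y,10r)$, which contains $0$. Points of a tail have time at least $k$, so a tail can meet $\Gamma$ only along the bottom path, which lies in $Y$.

Let $X$ be a tail based at $x$. We claim that
\begin{equation}\label{eq:barrier}
X\cap Y\subset B(x,s)\quad\Longrightarrow\quad X\cap Y^+\subset B(x,s+O(1/k)).
\end{equation}
Indeed, let $z\in X\cap Y^+\setminus Y$, $y=\arg z$ and $r=A_1/k$. If $B(y,10r)$ were disjoint from $B(x,s)$, then $\Gamma(y,r,1)$ would miss $X$ and would separate $z$ from the starting point of $X$.

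\emph{Step 2: tails drift linearly inside $Y$.} Let $s(\tau)$ be the supremum of $|w(z)-\ee(x)|$ over all $z\in X\cap Y$, where $X=R_t[k,\tau']$ is a tail based at $x$ and $\tau'\le\tau$. Put $s(\tau)=0$ for $\tau<k$. For such a point $z$, the image $f^{j_0}z\in Y^+$ either has time in $[k/2,k]$, or lies on a tail based at $x+j_0\rho$ that ends at time at most $\tau-j_0$. Apply \eqref{eq:position} in the first case and \eqref{eq:barrier} in the second. Together with \eqref{eq:drift}, this gives
\[s(\tau)\le s(\tau-j_0)+O(1/k).\]
Hence there is $s\asymp M/k$ such that $X\cap Y\subset B(x,s)$ for every tail $X$ based at $x$.

\emph{Step 3: tails outside $Y$.} Let $\sigma\le1/s$ be a large integer, and suppose that the arc $[x-2s,x+2s]$ contains none of the points $-i\rho$, $0\le i\le\sigma$. Then the angles $t_\rho(x\pm2s)$ share their first $\sigma$ digits. By \eqref{eq:position}, $\Gamma(x,2s,\sigma)\subset B(x,O(1/\sigma))$. This curve misses $X$ and separates the starting point of $X$ from $0$. Therefore
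\begin{equation}\label{eq:trapped}
X\subset B(x,O(1/\sigma)).
\end{equation}

Using (R1), fix $\kappa_2\in(0,1)$ such that, for $\sigma=\lfloor\kappa_2/s\rfloor$, we have $\|i\rho\|>4s$ whenever $1\le i\le\sigma+1$. Let $\sigma'=\lfloor\kappa_3/s\rfloor$, where $\kappa_3\ll\kappa_2$. If $[x-2s,x+2s]$ contains no point $-i\rho$ with $0\le i\le\sigma'$, then \eqref{eq:trapped} with $\sigma'$ finishes the proof.

Otherwise $\|x+j\rho-\rho\|\le2s$ for some $1\le j\le\sigma'+1$. By the choice of $\sigma$, \eqref{eq:trapped} applies to tails based at $x+j\rho$. Together with \eqref{eq:position}, this gives $f^j(X)\subset B(x+j\theta,s')$, where $s'\asymp s$, $s'\ge s$, and $s'$ does not depend on $\kappa_3$. Put $k'=\lfloor\kappa/(C_0^2s')\rfloor\le k$, and take $\kappa_3$ so small that $j\le k'/2$.

Let $W$ be the component of $f_\theta^{-j}(B(x+j\theta,C_0s'))$ containing $\Psi(\ee(x))$. By Lemma~\ref{lem:pullback}, $B(x,s')\subset W\subset B(x,C_0^2s')$. By Lemma~\ref{lem:close}(2) for $k'$, the maps $f^j$ and $f_\theta^j$ differ on $\partial W$ by at most $s'/2$ in the coordinate $w$. So $f^j(\partial W)$ misses $B(x+j\theta,s')$, and hence $X$ misses $\partial W$. Since $X$ starts in $W$, we conclude that $X\subset W$.
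\end{proof}

\subsection{Tubes}
For $i\in\Z/q$, let $\gamma_i$ be the ray of angle $t_\rho(i\rho)$. These rays land at $0$, and $f(\gamma_i(\tau))=\gamma_{i+1}(\tau-1)$. We surround each segment $\gamma_i[\ell,2\ell]$ by two disks $U_i\subset U_i^+$, the \emph{tubes of level $\ell$}.

Let $\ell$ be an integer such that $\ell\ge\ell_0$ and $k/\ell$ is large, where $\ell_0$ is a large constant. For $y\in\ell^{-1}\Z$, put
\[U(y,A)=\left\{z:\ \frac1{A\ell}<h(z)<\frac A\ell,\quad\|\arg z-y\|<\frac A\ell\right\}.\]
Choose $y=y(i)$ within $1/\ell$ of $i\rho$, and set $U_i=U(y,A_2)$ and $U_i^+=U(y,A_3)$. The constants are chosen as follows.
\begin{itemize}
\item By \eqref{eq:position}, we can take $A_2$ so that $\gamma_i[\ell,2\ell]$ lies in $U_i$ and has bounded hyperbolic diameter there.
\item By Lemma~\ref{lem:close}(1), $T>\kappa_4\ell$ on $U_i$ for some $\kappa_4>0$. Let $Q_j$ be the B\"ottcher box with times in $[\kappa_4\ell,2\ell]$ whose angles share their first $2\ell$ digits with $t_\rho(j\rho)$. By \eqref{eq:position}, we can take $A_3$ so that $Q_j\subset U_i^+$ whenever $Q_j$ meets $U_i$.
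\item We take $\ell_0$ so large that $U_i^+$ is a disk on which $T>1$.
\end{itemize}
We also allow the level $\ell=1$. In this case $U_i=U_i^+$ is the B\"ottcher box $\{0<\tau<3,\ \|t-y\|<1/4\}$, where $y\in\frac1{16}\Z$ is nearest to the angle of $\gamma_i$.

At each level, $T>0$ on the tubes, and every point lies in only $O(1)$ distinct tubes. Let $V_n(i)$ be the component of $f^{-n}(U_i^+)$ containing $\gamma_{i-n}[\ell+n,2\ell+n]$. By its \emph{degree} we mean the degree of $f^n\colon V_n(i)\to U_i^+$.

\begin{lem}\label{lem:few}
Let $U\subset U^+$ be tubes of level $\ell$, and let $V$ be a component of $f^{-n}(U^+)$ of degree at most $D$. Then the number of $j\in\Z/q$ such that
\[\gamma_j(\tau)\in U\quad\text{and}\quad\gamma_{j-n}(\tau+n)\in V\quad\text{for some }\tau\le2\ell\]
is $O(Dq/\min(n+\ell,m))$.
\end{lem}
\begin{proof}
Replacing $V$ by a forward image, we may assume that $n+3\ell\le m$. If $\ell=1$, then $V$ is a B\"ottcher box of angular width $2^{-n-1}$, and (R1) applies.

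Let $\ell\ge\ell_0$. By \eqref{eq:position}, the points $j\rho$ in question lie in an arc of length $O(1/\ell)$. By (R1) they give only $O(1)$ distinct boxes $Q_j$, all contained in $U^+$. The preimage $f^{-n}(Q_j)$ consists of disjoint boxes of angular width $2^{-n-2\ell}$, and at most $D$ of them meet $V$. By (R1), each such box meets $O(q/(n+\ell))$ of the $q$ rays.
\end{proof}

\subsection{Counting branched pullbacks}
Put $\mu=\min(M,k)$. We use two levels. The first is $\ell_1=\lfloor k/\sqrt\mu\rfloor$. The second is $\ell_2=\lfloor\kappa_5k/M\rfloor$ if this number is at least $\ell_0$, and $\ell_2=1$ otherwise. We take $\kappa_5$ so small that, in the former case, Lemma~\ref{lem:tails} applies and all tails have height less than $1/(A_3\ell_2)$. In both cases $\ell_2\asymp k/\mu$.

\begin{lem}\label{lem:level2}
At level $\ell_2$, the degrees of all the $V_n(i)$ are bounded.
\end{lem}
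\begin{proof}
The map $f\colon V_{n+1}(i)\to V_n(i)$ is branched only if $v\in V_n(i)$, and then $f^n(v)\in U_i^+$. So it suffices to bound the number of $n$ with $f^n(v)\in U_i^+$. For $\ell_2=1$ this is clear, since $T(f^nv)=m-n$.

Let $\ell_2\ge\ell_0$. Tails miss $U_i^+$, so $1\le m-n\le k$. Then \eqref{eq:position} gives $m-n\asymp\ell_2$ and $\|(n+1)\rho-i\rho\|\lesssim1/\ell_2$. By (R1), there are $O(1)$ such $n$.
\end{proof}

At level $\ell_1$, call $i\in\Z/q$ \emph{bad} if some $V_n(i)$ has degree greater than $1$.

\begin{lem}\label{lem:level1}
The number of bad indices is $O(q\ell_1k^{-1}\log M)$.
\end{lem}
\begin{proof}
Write $\ell=\ell_1$. For a bad $i$, let $n(i)$ be the least $n$ with $v\in V_n(i)$. Then $V_{n(i)}(i)$ has degree $1$, and $f^{n(i)}(v)\in U_i^+$. Let $J$ be the set of values of $n(i)$. Since $T>0$ on tubes, $J\subset[0,m)$.

Fix $n\in J$. The point $f^n(v)$ lies in $O(1)$ tubes, and only one component of the preimage of each of them contains $v$. By Lemma~\ref{lem:few}, there are $O(q/(n+\ell))$ indices with $n(i)=n$.

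Next we show that $J$ is sparse. By Lemma~\ref{lem:close}, there is a constant $A_4$ such that, for $j\le k/2$, the set $f^j(Y_k)$ misses $\Omega=\{h>A_4/k\}$. Recall that $Y_k$ contains $v$ and $\overline Z$. So $f^j\colon f^{-j}(\Omega)\to\Omega$ is a covering, and $f^{-j}(\Omega)\subset\C\setminus\overline Z$. Since $k/\ell$ is large, the tubes lie in $\Omega$ and have bounded hyperbolic diameter there. This has two consequences.

First, $J\cap[0,k/2]=\emptyset$. Second, by the Schwarz Lemma, $V_j(i)$ has bounded hyperbolic diameter in $\C\setminus\overline Z$ for $j\le k/2$. It contains the point $\gamma_{i-j}(\ell+j)$, whose height is $O(1/j)$. So there is a constant $A_5$ such that
\begin{equation}\label{eq:deep}
V_j(i)\subset\{h<1/(A_3\ell)\}\qquad\text{for }A_5\ell\le j\le k/2.
\end{equation}
Suppose $n<n'=n(i')$ both lie in $J$. Then $f^n(v)$ belongs both to $V_{n'-n}(i')$ and to a tube. By \eqref{eq:deep}, $n'-n\notin[A_5\ell,k/2]$.

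Thus every interval of length $k/2$ contains $O(\ell)$ elements of $J$. The number of bad indices is therefore at most
\[\sum_{n\in J}O\Big(\frac qn\Big)\lesssim\sum_{1\le j\le2M}\ell\cdot\frac q{jk}\lesssim\frac{q\ell\log M}k.\qedhere\]
\end{proof}

\subsection{The quotient torus}
Let $\varphi\colon\C\to\C$ be the linearizer of the repelling point $0$, so that $\varphi(0)=0$ and $\varphi(\ee(u)z)=f(\varphi(z))$. Put $\Phi=\varphi\circ\ee$. Then
\[\Phi(\xi+1)=\Phi(\xi),\qquad\Phi(\xi+u)=f(\Phi(\xi)).\]
The lattice $\Z+u\Z$ has covolume $|\Im u|$.

The ray $\gamma_0$ has a lift under $\varphi$ that lands at $0$. Taking a logarithm, we get a curve $\zeta\colon\R\to\C$ with $\Phi\circ\zeta=\gamma_0$. As in the proof of the Yoccoz inequality \cite{H}, the combinatorial rotation number gives $\zeta(\tau+q)=\zeta(\tau)-(qu-p')$ for some integer $p'\equiv p\pmod q$. Since $|u-p/q|\le1/2$,
\begin{equation}\label{eq:displacement}
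|\zeta(\tau+q)-\zeta(\tau)|\ge q|u-p/q|.
\end{equation}
For $i\in\Z$, put $\zeta_i(\tau)=\zeta(\tau+i)+iu$. Then $\Phi\circ\zeta_i=\gamma_i$.

\begin{lem}\label{lem:area}
Let $I$ be a set of $\ell$-separated integers contained in an interval of length $2q$. Suppose that, at level $\ell$, the degrees of the $V_n(i)$ are at most $D$ for all $i\in I$ and $n\ge0$. Then
\[\sum_{i\in I}\diam\zeta[i+\ell,i+2\ell]\lesssim\sqrt{\#I\cdot|\Im u|},\]
with a constant that also depends on $D$.
\end{lem}
\begin{proof}
Let $\widetilde U_i$ be the component of $\Phi^{-1}(U_i)$ containing $\zeta_i[\ell,2\ell]$. We first check that $\Phi\colon\widetilde U_i\to U_i$ is proper of degree at most $D$. Fix $n>m$. On $V_n(i)$ we have $T>m$, so this disk misses the orbit of $v$. Hence the inverse branches $V_n(i)\to V_{n+j}(i)$ are univalent. They form a normal family and tend to $0$ on a ray segment, so they tend to $0$ locally uniformly. They therefore define a branch of $\varphi^{-1}$ on $V_n(i)$ along the ray. This branch omits $0$, so it gives a branch of $\Phi^{-1}$. Now use $\Phi(\xi)=f^n(\Phi(\xi-nu))$.

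Put $\xi_i=\zeta_i(\ell)$ and $r_i=\dist(\xi_i,\partial\widetilde U_i)$. By \S\ref{ss:degree} and the Koebe Theorem,
\[\diam\zeta[i+\ell,i+2\ell]=\diam\zeta_i[\ell,2\ell]\lesssim r_i.\]

\emph{Claim.} For each $i\in I$, there are only $O(1)$ pairs $(i',\omega)\in I\times(\Z+u\Z)$ with $|\xi_{i'}+\omega-\xi_i|<\min(r_i,r_{i'})$.

Write $\omega=b'+bu$ and $j=i'+b$. The point $\xi_{i'}+\omega=\zeta_j(\ell-b)+b'$ lies in $\widetilde U_i$, so $\gamma_j(\ell-b)\in U_i$. Since $T>0$ on tubes, $b<\ell$. Symmetrically, $\xi_i-\omega\in\widetilde U_{i'}$ gives $b>-\ell$. The map $\xi\mapsto\Phi(\xi-nu)$ sends $\widetilde U_i$ into $V_n(i)$, so $\gamma_{j-n}(\ell-b+n)\in V_n(i)$. By Lemma~\ref{lem:few} with $n>m$, there are $O(Dq/m)=O(1)$ possible residues $j$ modulo $q$. For each of them, $|b|<\ell$ leaves $O(1)$ choices of $i'\in I$, and $b$ is then determined. Finally, $b'$ takes at most $D$ values. This proves the Claim.

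Let $\nu(r)$ be the number of $i\in I$ with $r\le r_i<2r$. By the Claim, the disks of radius $r/2$ around the corresponding points $\xi_i$ and all their lattice translates have bounded overlap. Hence $\nu(r)\lesssim|\Im u|/r^2$, and also $\nu(r)\le\#I$. Summing over dyadic $r$,
\[\sum_{i\in I}r_i\lesssim\sum_rr\min\big(\#I,\,|\Im u|/r^2\big)\lesssim\sqrt{\#I\cdot|\Im u|}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Consider the indices $i=i_0+j\ell_1$ with $0\le j<q/\ell_1$. The intervals $[i+\ell_1,i+2\ell_1]$ cover an interval of length $q$. Averaging over $i_0$ and using Lemma~\ref{lem:level1}, we can choose $i_0$ so that only $O(M\log M)$ of these indices are bad. Let $I_1$ be the set of the remaining ones. Then $\#I_1\lesssim q/\ell_1\asymp M\sqrt\mu$.

Cover the intervals with bad indices by intervals $[i+\ell_2,i+2\ell_2]$, where $i$ runs over a set $I_2\subset\ell_2\Z$ with
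\[\#I_2\lesssim M\log M\cdot\ell_1/\ell_2\asymp M\sqrt\mu\log M.\]
Lemma~\ref{lem:area} applies to $I_1$ at level $\ell_1$ and, by Lemma~\ref{lem:level2}, to $I_2$ at level $\ell_2$. Together with \eqref{eq:displacement}, this gives
\[q^2|u-p/q|^2\lesssim|\Im u|\,M^{3/2}\log M.\]
Since $q=Mk$ and $M^{-1/2}\log M\lesssim M^{-1/3}$, the theorem follows.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\subsection{From irrational rays to wakes}

\begin{lem}\label{lem:wake}
There is $L_0=L_0(N)$ with the following property. Let $\theta\in\Theta_N$ be irrational, and let $u$ near $\theta$ lie on the $\theta$-ray, with $m=m(u)\ge1$. If $p/q$ is a convergent of $\theta$ with $q\ge L_0m$, then there is $u'$ such that
\[c(u')\in\WW_{p/q}\setminus\Mandel,\qquad m(u')=m,\qquad|u'-u|\le|\Im u|/2.\]
\end{lem}
\begin{proof}
By (R3) and bounded type, if $L_0$ is large then all the angles of the wake differ from $t_\theta$ by a small multiple of $2^{-m}$. So the equipotential through $c(u)$ reaches the wake after a small hyperbolic length in $\C\setminus\Mandel$. Now apply \eqref{eq:metric} and the bound $\dist(c(u),\Mandel)\lesssim|\Im u|$.
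\end{proof}

In particular, $|\Im u'|\asymp|\Im u|$, and $|u'-x|\asymp|u-x|$ for every real $x$. We are free to enlarge $L_0$. We then fix $L$ so that there are always two convergents with $L_0m\le q\le Lm$, and we use only such convergents.

\subsection{Parapuzzle pieces}
Let $\theta=[0;a_1,a_2,\dots]\in\Theta_N$ be irrational, with convergents $p_n/q_n$, and let $k$ be large. Choose $n$ minimal with $q_n>k+1$. Let $\theta_-<\theta<\theta_+$ be the two numbers
\[[0;a_1,\dots,a_j,N+2,1,1,\dots],\qquad j=n,\ n+1.\]
They belong to $\Theta_{N+2}$ and satisfy $|\theta_\pm-\theta|\asymp k^{-2}$. They lie between $p_n/q_n$ and $p_{n+1}/q_{n+1}$, so by (R3) the angles $t_{\theta_\pm}$ share their first $k$ digits.

Let $\Pi_k$ be the Jordan domain bounded by:
\begin{itemize}
\item the parts of the two $\theta_\pm$-rays where $m\ge k$, with their landing points;
\item the short equipotential arc of time $k$ that joins them;
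\item the arc in $\HH$ corresponding to the upper semicircle over $[\theta_-,\theta_+]$.
\end{itemize}
The equipotential arc has bounded hyperbolic length in $\C\setminus\Mandel$. By \eqref{eq:metric}, all of its points are at comparable distances from $c(\theta)$. A point $c\in\Mandel\setminus\HH$ lies in $\Pi_k$ if and only if $\rot(c)\in(\theta_-,\theta_+)$. By the maximum principle for the subharmonic function $G_c(c)$, we have $m>k$ on $\Pi_k$.

\begin{prop}\label{prop:disk}
There is $\delta=\delta(N)>0$ such that every irrational $\theta\in\Theta_N$ satisfies $(*_{\delta,k})$ for all $k$.
\end{prop}
\begin{proof}
Let $\delta$ be small, and suppose that $k$ is the least integer for which $(*_{\delta,k})$ fails. By compactness, $k\to\infty$ as $\delta\to0$, uniformly in $\theta$. There is $u_0$ with $|u_0-\theta|<\delta/k^2$ and $m(u_0)\le k$. Then $c(u_0)\notin\Pi_k$ and $\Im u_0<0$.

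The segment from $\theta$ to $u_0$ must meet $\partial\Pi_k$, and it can do so only on a ray or on the equipotential arc. In either case, one of the $\theta_\pm$-rays contains a point $u$ with $m=m(u)\ge k$ and $|u-\theta|\lesssim\delta/k^2$. Apply Lemma~\ref{lem:wake} to this ray, with $N+2$ in place of $N$. If $L_0$ is large, we get $p/q\in\Theta_{N+2}$ and $u'$ with
\[|p/q-\theta|\asymp k^{-2},\qquad|u'-\theta|\lesssim\delta k^{-2}.\]

Let $k'=\lfloor k/A\rfloor$, where $A$ is a large constant independent of $\delta$. By the minimality of $k$, the condition $(*_{\delta,k'})$ holds. For large $A$, all the other hypotheses of Theorem~\ref{thm:key} hold with $k'$ as well. Therefore
\[|u'-p/q|^2\lesssim|\Im u'|\,k^{-2}\lesssim\delta k^{-4}.\]
But $|u'-p/q|\gtrsim k^{-2}$ when $\delta$ is small. This is a contradiction for small enough $\delta$.
\end{proof}

From now on $\delta$ is fixed.

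\begin{prop}\label{prop:ray}
Let $\theta\in\Theta_N$ be irrational, and let $u(m)$ be the point of time $m$ on the $\theta$-ray. For $m\ge m_0(N)$,
\[|u(m)-\theta|\asymp|\Im u(m)|\asymp m^{-2}.\]
\end{prop}
\begin{proof}
Let $\eta$ be a small constant, and suppose first that $u=u(m)$ satisfies $|u-\theta|\le\eta$. Take $p/q$ and $u'$ from Lemma~\ref{lem:wake}. Let $k$ be the largest integer with $|u'-\theta|\le\varepsilon_0\delta/k^2$. Then $k\ge k_0$ and $|u-\theta|\asymp|u'-\theta|\asymp k^{-2}$.

Suppose that $q/k$ is large. Since $|p/q-\theta|\le q^{-2}$, Theorem~\ref{thm:key} applies, and $|u'-p/q|\asymp k^{-2}$. We get $k^{-4}\lesssim k^{-4}(k/q)^{1/3}$. So $q/k$ is bounded, that is,
\begin{equation}\label{eq:upper}
|u(m)-\theta|\lesssim m^{-2}.
\end{equation}
In particular, the ray can cross the circle $|u-\theta|=\eta$ only at bounded times. Since the ray lands at $c(\theta)$, it stays inside this circle for $m\ge m_0$. So \eqref{eq:upper} holds for all such $m$.

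Now take $k=\lfloor m/A\rfloor$, where $A$ is a large constant. By \eqref{eq:upper}, Theorem~\ref{thm:key} applies to each of two convergents with $L_0m\le q\le Lm$. For both of them we get
\[|u-p/q|\le|u-u'|+|u'-p/q|\lesssim|\Im u|+|\Im u|^{1/2}/m\lesssim|\Im u|^{1/2}/m.\]
The two convergents are at distance $\gtrsim m^{-2}$ from each other. Hence $|\Im u|\gtrsim m^{-2}$.
\end{proof}

\begin{cor}\label{cor:piece}
For $k\ge k_1(N)$, every point of $\partial\Pi_k$ is at distance $\asymp k^{-2}$ from $c(\theta)$.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:ray} for $\theta_\pm$, the two ray segments lie within $O(k^{-2})$ of $\theta_\pm$, inside non-tangential sectors with vertices at $\theta_\pm$. Since $|\theta_\pm-\theta|\asymp k^{-2}$, they are at distance $\asymp k^{-2}$ from $\theta$. The same is then true of the equipotential arc, and it is clear for the semicircle.
\end{proof}

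\subsection{Scaling}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c\in\Mandel\setminus\HH$ and $k\ge k_1$. By Corollary~\ref{cor:piece} and the choice of $\theta_\pm$, both $|c-c(\theta)|$ and $\|\rot(c)-\theta\|$ are $\lesssim k^{-2}$ if $c\in\Pi_k$, and both are $\gtrsim k^{-2}$ if $c\notin\Pi_k$. For $c\ne c(\theta)$, apply this to the first $k\ge k_1$ with $c\notin\Pi_k$, and to $k-1$ if $k>k_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:molecule}]
The number $\theta$ is a quadratic irrational, so it has bounded type. The M\"obius map $g$ sends $[0,1]$ into $(0,1)$, so its repelling fixed point lies outside $[0,1]$. Linearizing $g$, we get $|g^n(\rho)-\theta|\asymp\lambda_\star^{-n}|\rho-\theta|$ on $[0,1]$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ray}]
The first two statements are Propositions~\ref{prop:disk} and~\ref{prop:ray}. The set $\Mandel\cap\Pi_k$ is connected, because it consists of a connected part of $\overline\HH$ together with whole limbs attached to it. So the third statement follows from Corollary~\ref{cor:piece}.
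\end{proof}

\subsection{Size of limbs}

\begin{proof}[Proof of Theorem~\ref{thm:limbs}]
Write $p/q=[0;a_1,\dots,a_n]$ with $a_j\le N$, and put
\[\theta=[0;a_1,\dots,a_n,4,1,1,\dots].\]
Then $|p/q-\theta|<q^{-2}$, and Theorem~\ref{thm:main} gives $\diam\LL_{p/q}\lesssim q^{-2}$.

For the lower bound we may assume that $q$ is large. For integers $\tau\in[q,2q]$, let $c_\tau$ be the point of time $\tau$ on the $\theta$-ray, and put $d_\tau=\dist(c_\tau,\Mandel)$. By Proposition~\ref{prop:ray},
\[|c_\tau-c(\theta)|\lesssim q^{-2},\qquad|c_\tau-c(p/q)|\gtrsim q^{-2}.\]
By Harnack's inequality, the disks around the points $c_\tau$ whose radii are a small fixed multiple of $d_\tau$ are disjoint. Comparing areas, we find $\tau$ with $d_\tau\lesssim q^{-5/2}$.

No fraction with denominator at most $4q$ lies strictly between $p/q$ and $\theta$. By (R3), $t_\theta$ is within $2^{-2q}\le2^{-\tau}$ of an endpoint of the arc $(t^-_{p/q},t^+_{p/q})$, and this arc has length at least $2^{-\tau}$. So the limb $\LL_{p/q}$ has harmonic measure $\gtrsim1$ in $\C\setminus\Mandel$, as seen from $c_\tau$. By Beurling's estimate, the part of $\Mandel$ at distance more than $Ad_\tau$ from $c_\tau$ has harmonic measure $O(A^{-1/2})$. Hence the limb contains a point within $O(q^{-5/2})$ of $c_\tau$. This point is at distance $\gtrsim q^{-2}$ from the root $c(p/q)$.
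\end{proof}

\section*{Conventions and Notations}
\begin{itemize}
\item $\Theta_N$: rotation numbers with partial quotients at most $N$.
\item $f_u$, $v_u$, $T_u$, $m(u)$, $R^u_t(\tau)$: the map, its critical value, the escaping times, and ray points, Section~\ref{s:back}.
\item $t_\rho(x)$, $t_\theta$, $t^\pm_{p/q}$: dynamical and parameter angles, Section~\ref{s:back}.
\item $w$, $h$, $B(x,s)$, $d(x,s)$: the coordinate, height, balls and diameters attached to the Siegel disk of $f_\theta$, Section~\ref{s:Siegel}.
\item $U_i\subset U_i^+$, $V_n(i)$: tubes and their pullbacks, Section~\ref{s:Yoccoz}.
\item $\Pi_k$: the parapuzzle piece around $c(\theta)$, Section~\ref{s:proofs}.
\end{itemize}

\end{document}
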